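\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dbar}{\overline{\partial}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The $L^p$ Range of the Bergman Projection on Convex Domains of High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every $p\neq 2$ there is a smoothly bounded convex domain on which neither the Bergman nor the Szeg\H{o} projection is bounded on $L^p$. In $\C^n$ this happens as soon as $|1-2/p|\geq 3/\sqrt n$. The order $n^{-1/2}$ is optimal for the Bergman projection among convex domains with the rotational symmetry of the examples. For $\C$-convex domains we show that the optimal order is $1/n$. The main tools are a holomorphic function on a thin cone that is orthogonal to all polynomials, and weighted $L^2$ estimates.
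\end{abstract}

\section{Introduction}

By theorems of McNeal and Stein, the Bergman projection $\PP$ and the Szeg\H{o} projection $\mathcal{S}$ of a smoothly bounded convex domain of finite type are bounded on $L^p$ for all $1<p<\infty$ (see \cite{MS1}, \cite{MS2}, and \cite{PS} for strongly pseudoconvex domains). In the plane, convexity alone gives the full range for $\PP$ (see \cite{LS}). The $L^2$ Sobolev theory does not need a type condition either: Boas and Straube \cite{BoS} showed that $\PP$ preserves every space $W^s$, $s\geq0$, on every smoothly bounded convex domain.

One may therefore ask which $L^p$ estimates follow from convexity alone. On worm domains the range of exponents can be an arbitrarily short interval around $2$ (see \cite{Ba}, \cite{BaS}), but these domains are far from convex. The standard convex example with a restricted range is the tube over the light cone, which is not smooth. There $\PP$ is unbounded for large $p$, but it is bounded for $3/2\leq p\leq 3$ in every dimension (see \cite{BBGR}). In this paper we show that no such interval is common to all convex domains, even smooth ones.

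We measure the range in the following way.

\begin{definition}
For a bounded domain $\Omega\subset\C^n$, put
$$\varepsilon(\Omega):=\sup\left\{\left|1-\frac2p\right| : 1<p<\infty \text{ and } \PP \text{ is bounded on } L^p(\Omega)\right\}.$$
\end{definition}

By duality and interpolation, $\PP$ is bounded on $L^p(\Omega)$ whenever $|1-2/p|<\varepsilon(\Omega)$. We call $\Omega$ \emph{$U(N)$-invariant} if it is preserved by all unitary transformations of the last $N$ coordinates. The main result is the following.

\begin{theorem}\label{main}
For every $n\geq 10$ there is a bounded convex domain $\Omega\subset\C^n$ with $C^\infty$ boundary such that $\PP$ is unbounded on $L^p(\Omega)$ and $\mathcal S$ is unbounded on $L^p(b\Omega)$ whenever $1<p<\infty$ and
$$\left|1-\frac2p\right|\geq\frac{3}{\sqrt n}.$$
The domain is $U(n-2)$-invariant, and its boundary is strongly convex away from one circle.
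\end{theorem}

In particular, $p=2$ is the only exponent for which either projection is bounded on all smoothly bounded convex domains.

To see how accurate the rate is, we also prove lower bounds. Recall that a domain is \emph{$\C$-convex} if each of its nonempty intersections with a complex line is connected and simply connected. Convex domains are $\C$-convex. The next theorem assumes no boundary regularity.

\begin{theorem}\label{positive}
Let $\Omega\subset\C^n$ be a bounded domain.
\begin{enumerate}[(a)]
\item If $\Omega$ is $\C$-convex, then $\varepsilon(\Omega)\geq 1/(4n)$.
\item If $\Omega$ is convex, then $\varepsilon(\Omega)\geq 1/(2n)$.
\item If $\Omega$ is convex and $U(n-k)$-invariant, where $1\leq k<n$, then
$$\varepsilon(\Omega)\geq \frac{1}{4\max\{k+1,\sqrt n\}}.$$
\end{enumerate}
\end{theorem}

This determines the dependence on the dimension for two classes of domains.

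\begin{corollary}\label{orders}
Let $n\geq10$. The infimum of $\varepsilon(\Omega)$ over bounded convex $U(n-2)$-invariant domains in $\C^n$ lies between $1/(4\sqrt n)$ and $3/\sqrt n$. The infimum over bounded $\C$-convex domains in $\C^n$ lies between $1/(4n)$ and $1/n$.
\end{corollary}

For the class of all bounded convex domains we obtain the bounds $1/(2n)$ and $3/\sqrt n$. We do not determine the exact order in that class.

The closest earlier result on the positive side concerns the Bergman kernel $K$. Chen \cite{Chen} proved that on a bounded domain of hyperconvexity index $\alpha>0$ one has $K(\cdot,x)\in L^p$ for $0\leq 1-2/p<\alpha/(2n)$. For convex domains this gives the exponents in Theorem \ref{positive}(b). We will see in Corollary \ref{kernel} that even this weaker property has no dimension-free version for convex domains.

Throughout, $A\lesssim B$ stands for $A\leq CB$, where $C$ may depend on the dimension and on the exponents that have been fixed. We write $A\approx B$ when $A\lesssim B\lesssim A$.

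\section{Background and Definitions}

We write $\mu$ for Lebesgue measure, $p'$ for the conjugate exponent of $p$, and $\langle f,g\rangle$ for the integral of $f\overline g$. The space of holomorphic functions in $L^p(\Omega)$ is $A^p(\Omega)$. If $\Omega$ is bounded and convex, then holomorphic polynomials are dense in $A^p(\Omega)$ for $1\leq p<\infty$: dilate about an interior point and apply the Oka--Weil theorem. If in addition $b\Omega$ is smooth, $\mathcal S$ is the orthogonal projection of $L^2(b\Omega)$, taken with surface measure, onto the Hardy space, which is the closure of the holomorphic polynomials. Both projections are self-adjoint, so it is enough to consider $p>2$.

We use three results from the literature. The first is H\"ormander's estimate, in a form that allows nonsmooth weights (see the appendix of \cite{Bl}).

\begin{theorem}\label{hormander}
Let $\varphi$ be plurisubharmonic on a pseudoconvex domain $G$. Let $v$ be a $\dbar$-closed $(0,1)$-form with coefficients in $L^2_{\mathrm{loc}}$. Suppose that $\ii\,\overline v\wedge v\leq \Theta\,\ii\partial\dbar\varphi$ as currents, where $\Theta\geq0$ is continuous. Then $\dbar u=v$ has a solution with
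$$\int_G|u|^2e^{-\varphi}\,d\mu\leq\int_G\Theta e^{-\varphi}\,d\mu.$$
\end{theorem}

The second collects basic properties of $\C$-convex domains (see \cite[Chapter 2]{APS}).

\begin{proposition}\label{cconvex}
Let $\Omega$ be a bounded $\C$-convex domain. Every point outside $\Omega$ lies on a complex hyperplane that misses $\Omega$, and in particular $\Omega$ is pseudoconvex. The image of $\Omega$ under a nonconstant complex affine function is simply connected.
\end{proposition}

The third follows from Prawitz's inequality and the growth theorem (see \cite[Chapter 2]{Du}).

\begin{proposition}\label{prawitz}
If $0<\tau<1/2$ and $\phi$ is univalent on the unit disc, then its Hardy space quasi-norm satisfies $\|\phi\|_{H^\tau}\leq C_\tau(|\phi(0)|+|\phi'(0)|)$.
\end{proposition}

Next we introduce the domain responsible for Theorem \ref{main}. It is a truncated cone over a thin sector.

\begin{definition}
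For $N\geq8$, let $\gamma=\pi/(4\sqrt N)$ and
$$D_N:=\{(z,w)\in\C\times\C^N: |z|<1,\ |w|<\Re z,\ |\arg z|<\gamma\}.$$
\end{definition}

The domain $D_N$ is bounded, convex and $U(N)$-invariant. Theorem \ref{main} is a consequence of the next two statements, taken with $N=n-2$.

\begin{theorem}\label{annihilator}
Let $2<p<\infty$ and $1-2/p\geq 3/\sqrt{N+2}$. There is a nonzero function $H\in A^{p'}(D_N)$ such that $\langle g,H\rangle=0$ for all $g\in A^p(D_N)$.
\end{theorem}

\begin{theorem}\label{transfer}
There is a bounded convex $U(N)$-invariant domain $\Omega\subset\C^{N+2}$, with $C^\infty$ boundary that is strongly convex away from one circle, which has the following property. If $2<p<\infty$ and the Bergman or the Szeg\H{o} projection of $\Omega$ is bounded on $L^p$ with norm $M$, then every $f\in A^{p'}(D_N)$ satisfies
\begin{equation}\label{norming}
\|f\|_{L^{p'}(D_N)}\leq \frac{pM}{2}\sup\{|\langle f,g\rangle| : g\in A^p(D_N),\ \|g\|_{L^p(D_N)}\leq1\}.
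\end{equation}
\end{theorem}

Indeed, \eqref{norming} fails for $f=H$. These two theorems are proved in Section \ref{necessity}, which can be read independently of Section \ref{sufficiency}.

\section{The Boundedness of the Projection Near $p=2$}\label{sufficiency}

All three parts of Theorem \ref{positive} use one weighted estimate, which is a form of a theorem of Berndtsson and Charpentier \cite{BC}. We include the proof because part (c) depends on how the admissible exponent $\beta$ grows with $A$.

\begin{lemma}\label{weighted}
Let $G$ be a bounded pseudoconvex domain. Let $h$ be a positive, bounded, continuous function on $G$ such that $-h$ is plurisubharmonic. For $A\geq0$, let $P_A$ be the orthogonal projection of $L^2(G,h^A d\mu)$ onto its holomorphic functions. If $\beta>0$ and $\kappa:=\beta^2/(A+\beta)<1$, then
$$\int_G|P_Af|^2h^{A-\beta}\,d\mu\leq\frac{1}{1-\kappa}\int_G|f|^2h^{A-\beta}\,d\mu.$$
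\end{lemma}

\begin{proof}
Fix $\delta>0$, and put $\varphi=-A\log h$ and $\psi=-\beta\log(h+\delta)$. The function $\psi$ is bounded. Since $-h$ is bounded and plurisubharmonic, it belongs to $W^{1,2}_{\mathrm{loc}}$, and
$$\ii\partial\dbar(\varphi+\psi)\geq\left(\frac{A}{h^2}+\frac{\beta}{(h+\delta)^2}\right)\ii\partial h\wedge\dbar h\geq\frac1\kappa\,\ii\partial\psi\wedge\dbar\psi.$$

Write $F=P_Af$, and let $\|\cdot\|$ be the norm of $L^2(G,e^{-\varphi-\psi}d\mu)$. Apply Theorem \ref{hormander} with the weight $\varphi+\psi$, the form $v=\dbar(e^\psi F)=e^\psi F\,\dbar\psi$, and $\Theta=\kappa e^{2\psi}|F|^2$. It shows that the distance from $e^\psi F$ to the holomorphic functions is at most $\sqrt\kappa\,\|e^\psi F\|$. Hence the orthogonal projection $g$ of $e^\psi F$ onto the holomorphic functions in this space satisfies
$$\|g\|^2\geq(1-\kappa)\int_G|F|^2e^{\psi-\varphi}\,d\mu.$$
As $\psi$ is bounded, $g$ also lies in the range of $P_A$. Therefore
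$$\|g\|^2=\int_GF\overline g\,e^{-\varphi}\,d\mu=\int_Gf\overline g\,e^{-\varphi}\,d\mu\leq\|g\|\left(\int_G|f|^2e^{\psi-\varphi}\,d\mu\right)^{1/2}.$$
Combine the two inequalities and let $\delta$ decrease to $0$.
\end{proof}

Now let $\Omega$ be bounded and $\C$-convex. We need Whitney-type balls adapted to $\Omega$; the ones below play the role of the extremal polydiscs in \cite{NPZ}. For $x\in\Omega$, let $\mathcal L_x$ be the set of complex affine functions $\ell$ that have no zero in $\Omega$ and satisfy $\ell(x)=1$. This set is bounded, and it is closed by Hurwitz's theorem. Define
$$\|v\|_x=\max_{\ell\in\mathcal L_x}|d\ell(v)|,\qquad B_t(x)=\{z\in\C^n:\|z-x\|_x<t\}.$$
No member of $\mathcal L_x$ vanishes in $B_1(x)$, so $B_1(x)\subset\Omega$ by Proposition \ref{cconvex}. Since $\Omega$ is bounded, $\|\cdot\|_x$ is a norm.

\begin{lemma}\label{cover}
There are points $x_i\in\Omega$ such that the balls $B_{1/4}(x_i)$ cover $\Omega$, while the balls $B_{1/2}(x_i)$ have overlap bounded in terms of $n$. Only finitely many of the latter meet any compact subset of $\Omega$.
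\end{lemma}

\begin{proof}
If $y\in B_{1/2}(x)$, then $1/2\leq|\ell(y)|\leq3/2$ for $\ell\in\mathcal L_x$. Since $\mathcal L_y=\{\ell/\ell(y):\ell\in\mathcal L_x\}$, we get
\begin{equation}\label{slow}
\tfrac23\|v\|_x\leq\|v\|_y\leq2\|v\|_x.
\end{equation}
Choose a maximal disjoint family of balls $B_{1/16}(x_i)$. For $z\in\Omega$, the ball $B_{1/16}(z)$ meets one of them. Then $\|\cdot\|_{x_i}\leq3\|\cdot\|_z$ by \eqref{slow}, and so $z\in B_{1/4}(x_i)$.

If $z\in B_{1/2}(x_i)$, then \eqref{slow} shows that $B_{1/16}(x_i)$ lies in $B_2(z)$ and has measure comparable to $\mu(B_2(z))$. This bounds the overlap. It also gives the last assertion, because $\mu(B_2(z))$ is bounded below on compact sets and $\mu(\Omega)<\infty$.
\end{proof}

Set $\alpha=1$ if $\Omega$ is convex, and $\alpha=1/2$ otherwise.

\begin{lemma}\label{barrier}
Let $0<\tau<\alpha$. For each $x\in\Omega$ there is a bounded pluriharmonic function $h_x$ on $\Omega$ such that
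$$h_x(z)\gtrsim(1+\|z-x\|_x)^\tau\ \text{ on }\Omega,\qquad h_x\lesssim1\ \text{ on }B_{1/2}(x).$$
The constants depend only on $n$ and $\tau$.
\end{lemma}

\begin{proof}
Choose $\ell_1,\dots,\ell_n\in\mathcal L_x$ that maximize $|\det(d\ell_1,\dots,d\ell_n)|$. The maximum is positive because $\|\cdot\|_x$ is a norm. By Cramer's rule, every $d\ell$ with $\ell\in\mathcal L_x$ is a combination of the $d\ell_j$ with coefficients of modulus at most $1$. Thus
$$\|z-x\|_x\leq\sum_{j=1}^n|\ell_j(z)-1|.$$

The set $U_j=\ell_j(\Omega)$ is a bounded simply connected domain that contains $1$ and omits $0$. We claim that it carries a bounded harmonic function $u_j$ with $u_j(\zeta)\geq|\zeta|^\tau$ and $u_j(1)\lesssim1$. If $\Omega$ is convex, some rotation $e^{\ii\vartheta}U_j$ lies in the right half-plane, and we take
$$u_j(\zeta)=\frac{\Re\,(e^{\ii\vartheta}\zeta)^\tau}{\cos(\pi\tau/2)}.$$
Otherwise, let $\phi$ map the unit disc conformally onto $U_j$ with $\phi(0)=1$. Koebe's theorem gives $|\phi'(0)|\leq4$. Let $u_j\circ\phi$ be the Poisson integral of the boundary values of $|\phi|^\tau$. The claim then follows from subharmonicity and Proposition \ref{prawitz}.

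The function $h_x=1+\sum_ju_j\circ\ell_j$ has the required lower bound, and $h_x(x)\lesssim1$. Harnack's inequality on the discs through $x$ in $B_1(x)$ gives $h_x\leq3h_x(x)$ on $B_{1/2}(x)$.
\end{proof}

We now pass from weighted $L^2$ estimates to $L^p$ estimates by majorizing a function in the dual of $L^{p/2}$ by an admissible weight, as in Rubio de Francia's extrapolation \cite{RdF}. Because the functions in question are holomorphic, only the averages over Whitney balls need to be majorized. Such averaging of a weight is due to B\'ekoll\'e \cite{Be}, and was carried out on domains of finite type by Huo, Wagner and Wick \cite{HWW}.

\begin{proof}[Proof of Theorem \ref{positive}(a) and (b)]
Suppose $0<1-2/p<\alpha/(2n)$. Then $s:=(p/2)'$ exceeds $2n/\alpha$, so we can choose $0<\tau<\alpha$ and $0<\beta<1$ with $\tau\beta s>2n$.

Let $g\geq0$ be a bounded function with compact support in $\Omega$ and $\|g\|_{L^s}=1$. Write $B_i=B_{1/2}(x_i)$, and let $g_i$ be the average of $g$ over $B_i$. Only finitely many $g_i$ are positive. Define
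$$h=\min_{g_i>0}\,g_i^{-1/\beta}h_{x_i},\qquad \sigma=h^{-\beta}=\max_i\,g_ih_{x_i}^{-\beta}.$$
Then $h$ satisfies the hypotheses of Lemma \ref{weighted}, and $\sigma\gtrsim g_i$ on $B_i$. Also,
$$\int_\Omega\sigma^s\,d\mu\lesssim\sum_ig_i^s\int_{\C^n}(1+\|v\|_{x_i})^{-\tau\beta s}\,d\mu(v)\lesssim\sum_ig_i^s\mu(B_i)\lesssim1,$$
by Jensen's inequality and the bounded overlap.

Let $f\in L^p(\Omega)$. By the sub-mean value property, the supremum of $|\PP f|^2$ on $B_{1/4}(x_i)$ is at most a constant times its average over $B_i$. Using this and Lemma \ref{weighted} with $A=0$, we find
\begin{align*}
\int_\Omega|\PP f|^2g\,d\mu&\lesssim\sum_ig_i\int_{B_i}|\PP f|^2\,d\mu\lesssim\int_\Omega|\PP f|^2\sigma\,d\mu\\
&\lesssim\int_\Omega|f|^2\sigma\,d\mu\leq\|f\|_{L^p}^2\|\sigma\|_{L^s}\lesssim\|f\|_{L^p}^2.
\end{align*}
Taking the supremum over $g$ gives $\|\PP f\|_{L^p}\lesssim\|f\|_{L^p}$.
\end{proof}

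For part (c) we reduce to a domain of dimension $k+1$. The remaining dimensions survive only as a power weight, and Lemma \ref{weighted} can absorb a power of size $\sqrt{n-k}$.

\begin{proof}[Proof of Theorem \ref{positive}(c)]
Let $N=n-k$. Convexity and invariance imply that
$$\Omega=\{(z,w)\in G\times\C^N:|w|<R(z)\},$$
where $G\subset\C^k$ is a bounded convex domain and $R$ is positive, bounded and concave. Let
$$\Omega_1=\{(z,\lambda)\in G\times\C:|\lambda|<R(z)\}.$$
This is a convex domain in $\C^{k+1}$; denote its Bergman projection by $\PP_1$. Let $P_A$ be as in Lemma \ref{weighted} with $h=R$. Integrating over the fibers, on which distinct monomials are orthogonal, we obtain
\begin{equation}\label{modes}
\PP(a(z)w^\nu)=(P_{2|\nu|+2N}\,a)(z)\,w^\nu,\qquad \PP_1(a(z)\lambda^m)=(P_{2m+2}\,a)(z)\,\lambda^m.
\end{equation}

Let $\Pi$ act on each disc $\{|\lambda|<R(z)\}$ as the orthogonal projection onto the closed span of $\{\lambda^m:m\geq N-1\}$. On the unit disc this is the Bergman projection minus an operator of finite rank with bounded kernel. By scaling, $\Pi$ is bounded on $L^q(\Omega_1)$ for $1<q<\infty$. Put $T=\PP_1\Pi$.

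Fix $p>2$ such that $\eta:=1-2/p$ is less than both $1/(4(k+1))$ and $1/(4\sqrt n)$. Define $q$ by $1-2/q=2\eta$, and let $\beta=4(N-1)\eta$. By part (b), $T$ is bounded on $L^q(\Omega_1)$. It is also bounded on $L^2(\Omega_1,R^{-\beta}d\mu)$. This is clear if $\beta=0$. If $\beta>0$, note that the terms $a(z)\lambda^m$ remain orthogonal in this space, and that $\Pi$ is a contraction on it. For $m\geq N-1$ we have $A=2m+2\geq2N\geq2\beta^2$, so Lemma \ref{weighted} applies to every term with $\kappa\leq1/2$.

Since $1/p=\frac12(1/2+1/q)$, interpolation with change of measure \cite{SW} shows that
\begin{equation}\label{Tbound}
T\ \text{ is bounded on }\ L^p(\Omega_1,R^{-\beta p/4}d\mu)=L^p(\Omega_1,R^{(N-1)(2-p)}d\mu).
\end{equation}

We return to $\Omega$. Let $Q$ be the Bergman projection in the variable $w$ alone. It is bounded on $L^p(\Omega)$, because the Bergman projection of the ball is bounded on $L^p$ (see \cite{FR}). Since $\PP=\PP Q$, it suffices to estimate $\PP f$ when $f\in L^p(\Omega)$ is holomorphic in $w$. For such $f$ and a unit vector $\zeta\in\C^N$, put
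$$f_\zeta(z,\lambda)=\lambda^{N-1}f(z,\lambda\zeta).$$
In polar coordinates, $\|f\|_{L^2(\Omega)}^2$ is a constant multiple of $\int\|f_\zeta\|_{L^2(\Omega_1)}^2\,d\zeta$. By \eqref{modes}, the identity $(\PP f)_\zeta=Tf_\zeta$ holds when $f=a(z)w^\nu$. By density, it holds for each of our functions $f$ and almost every $\zeta$.

Finally, the integral means of a holomorphic function $u$ on a disc increase with the radius. Hence
$$\int_{|\lambda|<R}|u|^p|\lambda|^{c}\,d\mu\approx R^c\int_{|\lambda|<R}|u|^p\,d\mu$$
for each fixed $c\geq0$. We use this with $c=2N-2$ and with $c=(N-1)p$ to get
$$\|f\|_{L^p(\Omega)}^p\approx\int_{|\zeta|=1}\int_{\Omega_1}|f_\zeta|^pR^{(N-1)(2-p)}\,d\mu\,d\zeta.$$
The same formula holds for $\PP f$, and \eqref{Tbound} completes the proof.
\end{proof}

\section{The Necessity of the Dependence on the Dimension}\label{necessity}

The irregularity on $D_N$ comes from a zero of a Fourier transform. Zeros of this kind also govern the Bergman kernel of the worm, and Barrett \cite{Ba} used scaling to carry their effect from a model domain to a smooth one. Fiber variables are used here to turn a weight into a domain, as in \cite{FR} and \cite{BFS}.

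The fiber of $D_N$ over $z=re^{\ii\theta}$ has volume $v_Nr^{2N}\cos^{2N}\theta$, where $v_N$ is the volume of the unit ball of $\C^N$. The opening $\gamma$ is chosen so that the angular factor varies little across the sector. The next lemma then locates a zero at distance $O(\sqrt N)$ from the origin, which is small compared with the real dimension $2N+2$.

\begin{lemma}\label{zero}
There is $t\in(0,6\sqrt N)$ such that
$$\int_{-\gamma}^\gamma e^{\ii t\theta}\cos^{2N}\theta\,d\theta=0.$$
\end{lemma}

\begin{proof}
The integral equals $2\gamma I(t)$, where
$$I(t)=\int_0^1\cos(t\gamma y)\cos^{2N}(\gamma y)\,dy.$$
Clearly $I(0)>0$. Bernoulli's inequality gives $0\leq1-\cos^{2N}\theta\leq N\theta^2$. Since $6\sqrt N\gamma=3\pi/2$ and $\pi^3<32$,
$$I(6\sqrt N)\leq\int_0^1\cos\frac{3\pi y}{2}\,dy+\frac{N\gamma^2}{3}=-\frac{2}{3\pi}+\frac{\pi^2}{48}<0.$$
The intermediate value theorem gives the zero.
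\end{proof}

\begin{proof}[Proof of Theorem \ref{annihilator}]
Take $t$ from Lemma \ref{zero}, and set
$$d=N+1,\qquad a=d-\frac t2,\qquad b=d+\frac t2.$$
Since $N(N+2)\leq(N+1)^2$, we have
$$\frac{t}{2d}<\frac{3\sqrt N}{N+1}\leq\frac{3}{\sqrt{N+2}}\leq1-\frac2p.$$
It follows that $a>0$ and $bp'<2d$. The function $z^{-b}$, taken with the principal branch, belongs to $L^s(D_N)$ exactly when $bs<2d$. So it lies in $A^{p'}(D_N)$ but not in $A^2(D_N)$.

We claim that nevertheless
\begin{equation}\label{functional}
|\langle q,z^{-b}\rangle|\lesssim\|q\|_{L^2(D_N)}
\end{equation}
for all holomorphic polynomials $q$. For $\Re z>0$, define
$$\Phi(z)=\int_0^zq(\zeta,0)\,\zeta^{a-1}\,d\zeta.$$
The mean value property on the fibers and the relations $a+b=2d$ and $b-a=t$ give
\begin{align*}
\langle q,z^{-b}\rangle&=v_N\int_{-\gamma}^\gamma e^{\ii b\theta}\cos^{2N}\theta\int_0^1q(re^{\ii\theta},0)\,r^{a-1}\,dr\,d\theta\\
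&=v_N\int_{-\gamma}^\gamma \Phi(e^{\ii\theta})\,e^{\ii t\theta}\cos^{2N}\theta\,d\theta.
\end{align*}
By Lemma \ref{zero}, we may subtract any constant from $\Phi$ in the last integral. This removes all dependence on the values of $q$ near the vertex. We subtract the average $c$ of $\Phi$ over
$$\Sigma=\{z\in\C:1/2<|z|<1,\ |\arg z|<\gamma\}.$$
The trace and Poincar\'e inequalities for $W^{1,1}$ on the Lipschitz domain $\Sigma$ yield
$$|\langle q,z^{-b}\rangle|\lesssim\int_{-\gamma}^\gamma|\Phi(e^{\ii\theta})-c|\,d\theta\lesssim\int_\Sigma|\Phi'|\,d\mu\lesssim\left(\int_\Sigma|q(z,0)|^2\,d\mu(z)\right)^{1/2}.$$
The radii of the fibers over $\Sigma$ are bounded below, so the sub-mean value property in $w$ proves \eqref{functional}.

By the Riesz representation theorem, there is $u\in A^2(D_N)$ with $\langle q,z^{-b}\rangle=\langle q,u\rangle$ for all polynomials $q$. Put $H=z^{-b}-u$. Then $H\in A^{p'}(D_N)$, and $H\neq0$ because $z^{-b}\notin A^2(D_N)$. The function $H$ is orthogonal to all polynomials, and so by density to all of $A^p(D_N)$.
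\end{proof}

Before smoothing the domain, we record the consequence for the kernel that was mentioned in the introduction.

\begin{corollary}\label{kernel}
Let $p$ be as in Theorem \ref{annihilator}, and let $K$ be the Bergman kernel of $D_N$. Then $K(\cdot,x)\notin L^p(D_N)$ for all $x$ outside a proper analytic subset of $D_N$.
\end{corollary}

\begin{proof}
If $K(\cdot,x)\in L^p(D_N)$, the formula $q(x)=\langle q,K(\cdot,x)\rangle$ extends from polynomials to $A^{p'}(D_N)$. Hence $H(x)=\langle H,K(\cdot,x)\rangle=0$.
\end{proof}

For the proof of Theorem \ref{transfer}, let $D$ be the translate of $D_N$ by $(-1/2,0)$. Then $0\in D$ and $\overline D\subset\{|x|<2\}$. We first construct a smooth convex function whose sublevel sets, at a sequence of small scales, approach the shape of $D$.

\begin{lemma}\label{profile}
There is a $C^\infty$ convex $U(N)$-invariant function $\chi\geq0$ on $\C^{N+1}$ that vanishes at $0$, tends to infinity at infinity, and has positive definite real Hessian away from $0$, with the following property. Let $k_j=2^{j^2+j}$ and
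$$E_j(x)=\big(1-\chi(2^{-j}x)\big)_+^{k_j/2},\qquad j\geq1.$$
Then $E_j\to1$ uniformly on $\overline D$, $E_j\to0$ pointwise off $\overline D$, and $E_j(x)\leq Ce^{-c|x|^2}$ with $C,c>0$ independent of $j$.
\end{lemma}

\begin{proof}
Choose a smooth convex function $\rho$ on $\mathbb R$ that vanishes on $(-\infty,0]$, has $\rho'>0$ on $(0,\infty)$, and is affine on $[1,\infty)$. Write $\overline D=\bigcap_{i\geq1}\{L_i\leq0\}$, where the $L_i$ are real affine functions with unit gradients that define supporting hyperplanes. Let $\chi_0$ be the average over $U(N)$ of
$$\rho(|x|^2-4)+\sum_{i\geq1}2^{-i}\rho(L_i(x)).$$
Then $\chi_0$ is smooth and convex, and its zero set is $\overline D$. Its Hessian is positive definite for $|x|>2$, and $\chi_0(x)\geq c|x|^2-C$. Moreover, $\chi_0$ and each of its derivatives are $O(1+|x|^2)$. Put
$$\chi(x)=\sum_{i\geq1}2^{-i^2}\chi_0(2^ix).$$
The series converges locally uniformly with all its derivatives. If $x\neq0$, then $|2^ix|>2$ for some $i$, so the Hessian of $\chi$ at $x$ is positive definite.

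Suppose $x\in\overline D$. Then $2^{i-j}x\in\overline D$ for $i\leq j$, and therefore
$$k_j\chi(2^{-j}x)\lesssim2^{j^2+j}\sum_{l\geq1}2^{-(j+l)^2}4^l\lesssim2^{-j}.$$
Thus $E_j\to1$ uniformly on $\overline D$. For arbitrary $x$, the term $i=j$ gives $k_j\chi(2^{-j}x)\geq2^j\chi_0(x)$. Hence $E_j\leq\exp(-2^{j-1}\chi_0)$, which proves the other two assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Define
$$\Omega=\{(\lambda,x)\in\C\times\C^{N+1}:|\lambda|^2+\chi(x)<1\}.$$
This domain is bounded, convex and $U(N)$-invariant. Its boundary is smooth, since the critical points of a convex function are minima. The Hessian of the defining function is positive definite where $x\neq0$, so $b\Omega$ is strongly convex away from the circle $\{|\lambda|=1,\ x=0\}$.

We treat the two projections together. Norms and pairings of functions of $(\lambda,x)$ are taken over $\Omega$ for $\PP$ and over $b\Omega$ for $\mathcal S$. If $u$ is a function on $B=\{\chi<1\}$, integration in $\lambda$ gives
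\begin{equation}\label{fiber}
\|\lambda^ku\|_{L^s}^s=c(ks)\int_B|u|^s(1-\chi)^{ks/2}J\,d\mu,
\end{equation}
where
\begin{align*}
c(y)&=\frac{2\pi}{y+2},& J&=1-\chi &&\text{on }\Omega,\\
c(y)&=2\pi,& J&=\big(1-\chi+\tfrac14|\nabla\chi|^2\big)^{1/2} &&\text{on }b\Omega.
\end{align*}
In both cases $J$ is positive, bounded and continuous on $B$, with $J(0)=1$, and
\begin{equation}\label{constants}
c(kp')^{1/p'}c(kp)^{1/p}\geq c(kp)\geq\frac2p\,c(2k).
\end{equation}

Assume that the projection is bounded on $L^p$ with norm $M$. Fix a nonzero holomorphic polynomial $q$ on $\C^{N+1}$. Let
$$f_j(\lambda,x)=\lambda^{k_j}q(2^jx),$$
and let $g_j$ be the projection of the bounded function $|f_j|^{p'-2}f_j$. Since the projection fixes $f_j$, we have $\langle f_j,g_j\rangle=\|f_j\|_{L^{p'}}^{p'}$. Also $\|g_j\|_{L^p}\leq M\|f_j\|_{L^{p'}}^{p'-1}$. Thus $g_j\neq0$ and
\begin{equation}\label{pair}
\|f_j\|_{L^{p'}}\|g_j\|_{L^p}\leq M|\langle f_j,g_j\rangle|.
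\end{equation}

The projection commutes with rotations of $\lambda$. So $g_j$ is an $L^2$ limit of polynomials in $x$ multiplied by $\lambda^{k_j}$. By \eqref{fiber} with $s=2$, these polynomials converge locally uniformly on $B$. Hence $g_j=\lambda^{k_j}u_j(2^jx)$, where $u_j$ is holomorphic on $2^jB$.

Let $J_j(x)=J(2^{-j}x)$, and define
$$F_j=qE_jJ_j^{1/p'},\qquad G_j=\frac{u_jE_jJ_j^{1/p}}{\|u_jE_jJ_j^{1/p}\|_{L^p(2^jB)}}$$
on $2^jB$. Extend both functions by zero to $\C^{N+1}$. We insert \eqref{fiber}, its polarized form for $s=2$, and \eqref{constants} into \eqref{pair}, and rescale $x$. The Jacobians cancel because $1/p+1/p'=1$. The result is
\begin{equation}\label{rescaled}
\|F_j\|_{L^{p'}(\C^{N+1})}\leq\frac{pM}{2}\left|\int_{\C^{N+1}}F_j\overline{G_j}\,d\mu\right|.
\end{equation}

By Lemma \ref{profile} and dominated convergence, $F_j\to q\mathbf 1_D$ in $L^{p'}$. Along a subsequence, $G_j$ converges weakly in $L^p$ to a function $g$ of norm at most $1$. On $D$, the function $G_j$ is a holomorphic function times a factor that tends to $1$ uniformly. Since $A^p(D)$ is weakly closed, $g|_D\in A^p(D)$. Passing to the limit in \eqref{rescaled}, we obtain
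$$\|q\|_{L^{p'}(D)}\leq\frac{pM}{2}\left|\int_Dq\overline g\,d\mu\right|.$$
After translating back, this is \eqref{norming} for polynomials. Both sides of \eqref{norming} are continuous on $A^{p'}(D_N)$, so the general case follows by density.
\end{proof}

This completes the proof of Theorem \ref{main}. For Corollary \ref{orders} we also need a $\C$-convex example. The computation is the one familiar from the Hartogs triangle (see \cite{CZ}).

\begin{proposition}\label{triangle}
For $n\geq2$, the domain
$$\Omega=\{(z,w)\in\C\times\C^{n-1}:|z-1|<1,\ |w|<|z|\}$$
is bounded and $\C$-convex, and $\varepsilon(\Omega)\leq1/n$.
\end{proposition}

\begin{proof}
The projective transformation $(\zeta,u)\mapsto(1/\zeta,u/\zeta)$ maps the convex domain $\{\Re\zeta>1/2\}\times\mathbb B_{n-1}$ biholomorphically onto $\Omega$. It takes complex lines to complex lines, so $\Omega$ is $\C$-convex.

The map $(z,w)\mapsto(z-1,w/z)$ takes $\Omega$ onto the product of the unit disc and $\mathbb B_{n-1}$, and sends $(1,0)$ to the origin. By the transformation law, $K(\cdot,(1,0))$ is a nonzero multiple of $z^{1-n}$. This function lies in $L^p(\Omega)$ only if $(n-1)p<2n$, that is, only if $1-2/p<1/n$. By the mean value property, it is a multiple of the projection of the characteristic function of a small ball centered at $(1,0)$. Hence $\PP$ is unbounded on $L^p(\Omega)$ when $1-2/p\geq1/n$.
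\end{proof}

\begin{proof}[Proof of Corollary \ref{orders}]
The first statement follows from Theorem \ref{main} and Theorem \ref{positive}(c) with $k=2$. The second follows from Proposition \ref{triangle} and Theorem \ref{positive}(a).
\end{proof}

\section{Concluding Remarks}

Smoothness and convexity guarantee no $L^p$ estimate for the Bergman or Szeg\H{o} projection at any fixed $p\neq2$ once the dimension is allowed to grow. Two quantitative questions remain.

The first is whether $\varepsilon(\Omega)\geq c/\sqrt n$, with an absolute constant $c$, for every bounded convex domain in $\C^n$. The proof of Theorem \ref{positive}(c) uses the symmetry to diagonalize $\PP$, and Proposition \ref{triangle} shows that a general proof would have to use more than $\C$-convexity.

The second is the exact value of the infimum of $\varepsilon(\Omega)$ over $\C$-convex domains. For $n=1$ these are the simply connected domains, and the problem is tied to Brennan's conjecture (see \cite{He}, \cite{BIPS}). For $n\geq2$, our bounds determine the infimum within a factor of $4$.

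\end{document}
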